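# Testing k-wise uniformity: an n^{2k/3} tester and a lower bound beyond n^{k/2}

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since 2007, the number of samples needed to test whether a distribution on n bits is k-wise uniform has been known only to lie between about n^{k/2} and n^k. We show that, for large k, neither is the answer. We give a tester using Õ(n^{2k/3}) samples, and prove that n^{5k/8−1−ε} samples are necessary at constant distance. For small distance parameters the tester is optimal up to a factor n^{2/3+ε}, whose exponent is independent of k. We determine the exponent exactly for k=2, where it is 1, and for k=3, where it is 4/3. We also disprove the O'Donnell–Zhao conjecture on closeness to k-wise uniformity for every odd k≥5, and prove it up to logarithms for k=3.

## 1. Introduction

A distribution φ on {±1}^n is *k-wise uniform* if E_φ x^S=0 for all 1≤|S|≤k, where x^S=∏_{i∈S}x_i. It is *(β,k)-wise uniform* if these expectations are at most β in absolute value. Let dist_k(φ) be the total variation distance from φ to the set of k-wise uniform distributions.

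Let S_k(n,δ) be the least number of samples with which one can accept every k-wise uniform φ and reject every φ with dist_k(φ)>δ, each with probability at least 2/3.

Throughout, k≥2 is fixed, h=⌊k/2⌋, and n is large. Constants may depend on k and on a fixed ε>0. The notation Õ hides powers of log n.

### Previous bounds

Alon, Andoni, Kaufman, Matulef, Rubinfeld and Xie [AAKMRX] proved S_k=Õ(n^k/δ²), and S_k=Ω(n^{(k−1)/2}/δ) for k>2. O'Donnell and Zhao [OZ] improved the upper bound to O(n^k/δ²) and gave the lower bound Ω(n/δ²) for k=2. I know of no later improvement, so at least a quadratic gap remained for every k≥2.

O'Donnell and Zhao also showed that n^{k/2}δ^{−2}·polylog(n/δ) samples suffice if the tester need only accept the *fully* uniform distribution. The recent tester of [ADLY] also has this null hypothesis. A lower bound polynomially above n^{k/2} therefore needs other yes-instances.

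For the closeness problem, posed in [AGM], they proved that every (β,k)-wise uniform φ has dist_k(φ)=O(n^{k/2}β), which is tight for even k. They conjectured the bound O(n^{⌊k/2⌋}β) for all k.

### Results

**Theorem 1.** For every k≥2 and 0<δ<1,

$$S_k(n,\delta)=O\!\left(\frac{n^{2k/3}\log^{1/3}n}{\delta^{4/3}}+\frac{n^{k/2}}{\delta^2}\right).$$

**Theorem 2.** For every k≥2 and ε>0 there are c,δ₀>0 such that the following hold for all δ≤δ₀.

(a) If k≥10, then

$$S_k(n,\delta)\ \ge\ c\,n^{-\varepsilon}\min\left\{\frac{n^{5k/8-1}}{\delta^2},\ \frac{n^{2(k-1)/3}}{\delta^{4/3}}\right\}.$$

(b) S₃(n,δ) ≥ c·n^{4/3−ε}/δ^{4/3}.

(c) S_k(n,δ) ≥ c·n^{⌊k/2⌋}/δ².

**Theorem 3.** S₂(n,δ)=Õ(n/δ²) and S₃(n,δ)=Õ(n^{4/3}/δ²).

The exponent of n at small constant δ changes as follows. Lower bounds are up to an arbitrarily small ε.

| k | Previously | This paper |
|---|---|---|
| 2 | between 1 and 2 | 1 |
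| 3 | between 1 and 3 | 4/3 |
| 4,…,9 | between (k−1)/2 and k | between ⌊k/2⌋ and 2k/3 |
| ≥10 | between (k−1)/2 and k | between 5k/8−1 and 2k/3 |

There are three further consequences.

- For k≥10, testing k-wise uniformity is polynomially harder than distinguishing uniform from far-from-k-wise-uniform.
- For k≥10 and all δ≤n^{−k/16−1/2}, Theorem 1 is optimal up to a factor O(n^{2/3+ε}).
- For even k and δ≤n^{−k/4}/√(log n), we have S_k(n,δ)=Θ(n^{k/2}/δ²).

The exact exponent at constant δ remains open for k≥4.

**Theorem 4.** For odd k≥3 and every 0<β≤c·n^{−k/2}, there is a (β,k)-wise uniform φ with

$$\mathrm{dist}_k(\varphi)\ \ge\ c\,n^{k/2-1/(k-1)}\beta .$$

Hence the O'Donnell–Zhao conjecture is false for every odd k≥5. On the other hand, every (β,3)-wise uniform φ has dist₃(φ)=O(βn log³n).

### Sources of the ideas

The tester combines the LP duality of [OZ] with preconditioning by an empirical second-moment matrix. The preconditioning resembles flattening in distribution testing [DK] and spectral regularization of kernel tests [HSL]. An additional ℓ∞ test is used because the dual witness is bounded on one side only.

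The lower bound embeds the heavy/light construction from closeness testing [BFRSW, CDVV] in a modified dual BCH code. The main task is to keep the yes-instances exactly k-wise uniform without revealing which points are heavy.

## 2. Tools

Write U for the uniform distribution, |·| for the Euclidean norm, and ‖·‖ for the operator norm. We use two standard facts.

**Hypercontractivity** [O, Chapters 9 and 11]. If f has degree at most k on the cube, then ‖f‖₂≤e^k‖f‖₁. If also f≠0 and E_U f=0, then Pr_U[f>0]≥e^{−2k}/4. A polynomial of degree at most 2 in Gaussian variables satisfies ‖f‖_t≤t‖f‖₂ for t≥2.

**Matrix Bernstein** [T]. Let Z be a random a×b matrix with ‖Z‖≤R and ‖EZZᵀ‖, ‖EZᵀZ‖≤v. Put ℓ=log((a+b)/ζ). With probability at least 1−ζ, the average of m independent copies of Z is within O(√(vℓ/m)+Rℓ/m) of EZ.

**Lemma 5.**

(a) If dist_k(φ)>δ, there is f of degree at most k with E_U f=0, f≥−1, ‖f‖₂≤e^k and E_φ min(f,1)>δ.

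(b) If p≥0 has degree at most k and p≤M on the support of φ, then dist_k(φ)≥(E_φp−E_Up)/M.

*Proof.* The number 1−dist_k(φ) is the largest mass of a nonnegative measure dominated both by φ and by some k-wise uniform distribution. By LP duality it equals the minimum of E_Up+E_φ(1−p)₊ over all p≥0 of degree at most k. Thus

$$\mathrm{dist}_k(\varphi)=\max_{p\ge0,\ \deg p\le k}\big[\mathbb E_\varphi\min(p,1)-\mathbb E_Up\big].$$

For (b), use p/M. For (a), a maximizer has E_Up<1. Take f=p−E_Up and apply hypercontractivity to p. ∎

## 3. The tester

**Lemma 6.** Let X∈ℝ^N be random with |X|²≤N. Let Σ=EXXᵀ and 1≤λ≤N. Draw m₀=⌈C(N/λ)log N⌉ copies X_j and put

$$\hat\Sigma=\operatorname{avg}_jX_jX_j^{\mathsf T},\qquad B=(\hat\Sigma+\lambda I)^{-1},\qquad W=B(\hat\Sigma+\lambda^2I)B .$$

With probability at least 0.99, Σ⪯2B⁻¹. On this event the following hold for any random X′ with |X′|²≤N, second moment Σ and mean μ, and any 0<η≤1.

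(i) O((N/λ)η⁻²log N) fresh samples of X′ estimate all the numbers X_jᵀBμ to within η, with failure probability at most N⁻².

(ii) O(√(Nλ)/η²) fresh samples distinguish μ=0 from μᵀWμ≥η², with probability at least 0.99.

*Proof.* Apply matrix Bernstein to (Σ+λI)^{−1/2}XXᵀ(Σ+λI)^{−1/2}, with R=v=N/λ. This gives Σ̂+λI⪰(Σ+λI)/2, and hence Σ⪯2B⁻¹.

(i) We have |X_jᵀBX′|≤N/λ and E(X_jᵀBX′)²≤2X_jᵀBX_j≤2N/λ. Apply Bernstein's inequality and a union bound over j.

(ii) For t≥0 we have t+λ²≤(t+λ)² and t+λ²≤λ(t+λ). Hence W⪯I, and Γ=W^{1/2}ΣW^{1/2} satisfies tr Γ≤N and ‖Γ‖≤2λ. Let Y,Y′ be independent averages of m samples each. Then YᵀWY′ has mean a=μᵀWμ and variance at most

$$\frac{2\|\Gamma\|a}{m}+\frac{\operatorname{tr}\Gamma^2}{m^2}\le\frac{4\lambda a}{m}+\frac{2\lambda N}{m^2}.$$

Threshold at η²/2 and apply Chebyshev's inequality, using λ≤√(Nλ). ∎

**Proof of Theorem 1.** For x∼φ let X=(x^S)_{1≤|S|≤k}. Its dimension is N=Θ(n^k), and |X|²=N. Let μ=EX and

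$$\lambda=\max\{1,(N\delta^4\log^2N)^{1/3}\},\qquad \eta=\delta/(1+e^k).$$

Draw samples x_j with feature vectors X_j, and form B and W as in Lemma 6. Put g_j=X_jᵀBμ. The tester runs two checks on fresh samples.

1. Estimate every g_j to within 1/40. Reject if some estimate exceeds 1/40 in absolute value.
2. Run the test of Lemma 6(ii). Reject if it reports μᵀWμ≥η².

Otherwise it accepts. It runs in polynomial time and uses O((N/λ)log N+√(Nλ)/δ²) samples, which is the claimed bound. If φ is k-wise uniform, then μ=0 and it accepts with probability above 0.9.

Suppose dist_k(φ)>δ. Take f from Lemma 5(a), let f̂ be its coefficient vector, and put τ=E_φ(f−1)₊. Then E_φf>δ+τ. By Markov's inequality, avg_j(f(x_j)−1)₊≤20τ with probability at least 0.95. Assume this holds. We have the identities

$$\mu=\operatorname{avg}_j g_jX_j+\lambda B\mu,\qquad \mu^{\mathsf T}W\mu=\operatorname{avg}_jg_j^2+|\lambda B\mu|^2 .$$

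Also |f|≤1+(f−1)₊, because f≥−1. If both max_j|g_j|≤1/20 and μᵀWμ<η² held, we would get

$$\mathbb E_\varphi f=\operatorname{avg}_jg_jf(x_j)+\langle\hat f,\lambda B\mu\rangle\le\eta+\tau+e^k\eta=\delta+\tau,$$

a contradiction. So one of the two conditions fails, and the corresponding check detects this. The total error probability is below 0.1. ∎

## 4. The main lower bound

This section proves Theorem 2(a,b). Assume k≥10 or k=3, and ε≤1/4. Let s be a power of two with n/(2k)<s≤n/k. We work on ks coordinates, since appending independent uniform bits preserves dist_k. "With high probability" means with probability 1−o(1) as s→∞.

### 4.1 The code

For a finite field F of characteristic 2 and z∈F^h, define

$$y_z(a)=(-1)^{\operatorname{Tr}(z_1a+z_2a^3+\dots+z_ha^{2h-1})}\qquad(a\in F).$$

The *syndrome* of a set S⊆F is (∑_{a∈S}a^{2t−1})_{t≤h}. We use two classical facts [MS].

- **BCH bound.** A set of size at most 2h that contains a nonzero element has nonzero syndrome. In particular, sets of any fixed size u≤h are determined by their syndromes.
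- **Weil–Carlitz–Uchiyama bound.** For z≠0, |∑_a y_z(a)|≤2h√|F|.

For k≥10, take |F|=2^{⌈log₂k⌉}s and Z=F^h. Let P be the least power of two with P^k≥s^{k−h+ε}, so that √s≤P≤s. Let G be the binary vector space of size P. Choose kP disjoint *classes* C_{j,c}⊂F, for j∈[k] and c∈G, each of size s/P. The coordinates of the cube are the elements of the classes. *Block j* is ⋃_c C_{j,c}, and an element a∈C_{j,c} has *colour* c(a)=c.

For k=3, take P=s, singleton classes, Z={0} and y₀≡1.

In both cases let Ω=Z×G^k, so |Ω|≥s^k. For z∈Z and i∈G, define a sign vector on block j by

$$v^j_{z,i}(a)=y_z(a)(-1)^{i\cdot c(a)}.$$

Write a point of the cube as x=(x¹,…,x^k). For ω=(z,i₁,…,i_k), put

$$\xi_z^j(x)=\big(\langle v^j_{z,i},x^j\rangle/s\big)_{i\in G},\qquad \psi_\omega(x)=\prod_j\xi^j_z(x)_{i_j},\qquad \rho_z(x)=\prod_j|\xi_z^j(x)| .$$

Each ψ_ω is a homogeneous multilinear polynomial of degree k.

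**Lemma 7.** The classes can be chosen so that, for all x in the cube:

(G1) ∑_ω ψ_ω(x)² = ∑_z ρ_z(x)² ≤ C|Ω|/s^k.

(G2) The sum of those ρ_z(x) that exceed 1/s is at most 2k.

*Proof.* For k=3 both follow from Parseval's identity. For k≥10, choose the classes uniformly at random.

(G1) Group the s^k tuples having one entry in each block into *fibres*, according to their syndrome and colour vector. We claim that with high probability all fibres have size O(1).

Fix a constant t. If a fibre has more than t^k tuples, we can greedily select t of them so that each has an entry not used by its predecessors. We take a union bound over such sequences, for a fixed syndrome and colour vector.

A tuple with u≥1 new entries can be chosen in O_t(s^{(u−h)₊}) ways, because its syndrome determines min(u,h) of the new entries, up to order, from the other entries. The new entries land in their prescribed classes with conditional probability O(P^{−u}). Moreover,

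$$s^{(u-h)_+}P^{-u}\le s^{-\varepsilon}\qquad(1\le u\le k).$$

There are at most s^{2k} fibres. So the failure probability is O_t(s^{2k−εt}), which is o(1) for t large. This proves the claim.

The function ω↦s^kψ_ω(x) is the Fourier transform, on F^h×G^k, of the function giving the sum of the monomials in each fibre. By the claim, the squares of these sums total O(s^k). Parseval's identity gives (G1).

(G2) Each class is a uniformly random subset of F of its size. Apply the Weil bound and Hoeffding's inequality for sampling without replacement. With high probability, every y_z with z≠0 has average of absolute value at most γ=C√(P log s/s) on every class.

The vectors v^j_{z,i}/√s, for i∈G, form an orthonormal basis of a subspace E^j_z. So |ξ^j_z(x)| is the length of the projection of the unit vector x^j/√s onto E^j_z.

Another orthonormal basis of E^j_z consists of the normalized restrictions of y_z to the classes in block j. In these bases, the cross Gram matrix of E^j_z and E^j_{z′} for z≠z′ is diagonal, with entries at most γ in absolute value. Hence, for any set of t labels z,

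$$\sum_z|\xi_z^j(x)|^2\le1+t\gamma .$$

Apply this to Z_j={z : |ξ^j_z(x)|²>2γ}. We get |Z_j|γ≤1, so the sum over Z_j is at most 2. Since ρ_z≤max_j|ξ^j_z|², the sum of ρ_z over ⋃_jZ_j is at most 2k. Every other label satisfies

$$\rho_z\le(2\gamma)^{k/2}=\tilde O(s^{-(h-\varepsilon)/4})<1/s,$$

because h≥5. ∎

Fix such classes. We map (ω,σ)∈Ω×{±1} to the random point

$$x=(b_1v^1_{z,i_1},\dots,b_kv^k_{z,i_k}),\tag{1}$$

where b∈{±1}^k is uniform subject to ∏_jb_j=σ. Let u and ū be the uniform distributions on Ω and Ω×{±1}. Let 𝒱 be the span of the functions on Ω that depend only on z and at most h of the indices i_j.

**Lemma 8.** Suppose σ is uniform and independent of ω, and E g(ω)=E_u g for all g∈𝒱. Then the point (1) is k-wise uniform.

*Proof.* Let 1≤|S|≤k. The vector b is uniform and independent of ω, so E x^S=0 unless S meets each block evenly. In that case |S|≤2h and S meets at most h blocks. So x^S is a function in 𝒱, and we may assume ω∼u.

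For k≥10, averaging over z gives zero by the BCH bound. For k=3, S consists of two elements of one block with different colours, and averaging over that block's index gives zero. ∎

The reproducing kernel of 𝒱 in L²(u) is

$$K_\omega(\omega')=|Z|\,\mathbf 1[z=z']\sum_{J\subseteq[k],\,|J|\le h}\ \prod_{j\in J}\big(P\,\mathbf 1[i_j=i'_j]-1\big).$$

That is, E_u[K_ω g]=g(ω) for g∈𝒱. The kernel is symmetric and satisfies

$$\mathbb E_u|K_\omega|\le\kappa:=3^k,\qquad |K_\omega(\omega')|\le D:=2^k|Z|P^h.\tag{2}$$

For k=3, D=O(s). For k≥10, D=O(s^{3k/4+ε/2}), because h+h(k−h)/k=k−(k−h)²/k≤3k/4.

### 4.2 A bounded random polynomial

Put L=s^{k−1−ε}. Let 𝓛 be a Poisson process on Ω×{±1} with intensity Lū. Its points are the *light atoms*. Define

$$f=\sum_{(\omega,\sigma)\in\mathcal L}\sigma\psi_\omega .$$

To bound f we need an estimate for sparse tensors, proved by a discrepancy argument in the style of [FKS].

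**Lemma 9.** In each cell of [P]^k independently, place a Poisson number of independent uniform signs, the mean number being at most P^{−1−ε}. Let T be the tensor of cell sums. For every constant A there is C such that, with probability at least 1−P^{−A},

$$|T(\xi^1,\dots,\xi^k)|\le C\prod_j|\xi^j|\qquad\text{for all }\xi^1,\dots,\xi^k.$$

*Proof.* Consider a box with one side equal to [P] and other sides of sizes t₂≥…≥t_k≥1. The number of signs in it is Poisson with mean at most P^{−ε}t₂⋯t_k. It reaches

$$M=\max\{C't_2,\ P^{-\varepsilon/2}t_2\cdots t_k\}$$

with probability at most (eP^{−ε/2})^M≤P^{−εC′t₂/3}. There are at most k(P+1)^{kt₂} such boxes for each t₂. So for C′ large, all the boxes obey this bound except with probability P^{−A}/2. Condition on positions for which they do.

Take vectors in {0,±1}^P whose support sizes, when sorted, are t₁≥…≥t_k. The value of T on them is a sum of at most M independent signs. Apply Hoeffding's inequality and a union bound over the at most (2P+1)^{kt₁} choices for each t₁. Except with probability P^{−A}/2, all these values are at most min{M, C√(Mt₁log P)} in absolute value, and hence at most

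$$Ct_2+CP^{-\varepsilon/4}\sqrt{t_1\cdots t_k\log P}.\tag{3}$$

By multilinearity, (3) also holds for vectors with entries in [−1,1] and supports of at most these sizes.

Now let the ξ^j be unit vectors. Sort the coordinates of each by decreasing absolute value, and split it into pieces with ranks in [2^l,2^{l+1}), for l≥0. Write the supremum norm of piece l as 2^{−l/2}a_j(l). Comparing each piece with the preceding one gives ∑_l a_j(l)²≤3.

Expand T over the pieces. By symmetry it suffices to bound the terms with l₁≥…≥l_k. The first term of (3) contributes at most

$$C\sum_{l_1\ge l_2}2^{-(l_1-l_2)/2}a_1(l_1)a_2(l_2)\ \prod_{j\ge3}\sum_l2^{-l/2}a_j(l)=O(1).$$

The second contributes O(P^{−ε/4}log^{k+1}P)=o(1). ∎

**Lemma 10.** With high probability, max_x|f(x)|≤C₀ for a constant C₀.

*Proof.* Write f(x)=∑_z T_z(ξ¹_z(x),…,ξ^k_z(x)), where T_z collects the light atoms with label z. These tensors are independent and symmetrically distributed.

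Since L/|Ω|≤P^{−1−ε} and |Z|≤P^{O(1)}, with high probability all of them satisfy the bound of Lemma 9. Replace any that does not by zero. This preserves independence and symmetry, and does not increase variances.

Fix x. By (G2), labels with ρ_z(x)>1/s contribute O(1) in total. The remaining terms are independent, centered, and O(1/s) in absolute value. By (G1), their total variance is at most

$$\frac L{|\Omega|}\sum_z\rho_z(x)^2=O(L/s^k)=O(1/s).$$

By Bernstein's inequality, their sum exceeds a large constant in absolute value with probability at most 4^{−ks}. Take a union bound over the 2^{ks} points x. ∎

### 4.3 The two instances

Let 1/L≤α≤1/4, and set

$$r=\max\{s^{\varepsilon/2}D,\ L^{2/3}\alpha^{-4/3}\},\qquad m=\frac{s^{-\varepsilon}L}{\alpha^2\sqrt r},\qquad w=\frac1{8\kappa r},\qquad a=\frac{m\alpha}L .\tag{4}$$

Then m≤r≤L² and m→∞. Let ℋ, the *heavy atoms*, be a Poisson process on Ω with intensity ru, independent of 𝓛. Write [ω,σ] for a unit point mass, and define measures on Ω×{±1} by

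$$\varphi_0=\Big(1-w\sum_{\omega\in\mathcal H}K_\omega\Big)\bar u+w\sum_{\omega\in\mathcal H}\frac{[\omega,1]+[\omega,-1]}2,$$

$$\varphi_1=\varphi_0-\alpha e^{-a}\bar u+\frac\alpha L\sum_{(\omega,\sigma)\in\mathcal L}[\omega,\sigma].$$

Call a multiset Ξ of points of Ω *regular* if w∑_{ω∈Ξ}|K_ω(ω′)|≤1/2 for all ω′. A Poisson process with intensity at most 2ru is regular with high probability. Indeed, by (2) each such sum has mean at most 1/4 and summands at most wD≤s^{−ε/2}. A Chernoff bound and a union bound over ω′ therefore apply. When ℋ is regular, φ₀ and φ₁ are nonnegative.

**The yes-instance.** By the reproducing property, φ₀ integrates every g∈𝒱 exactly as u does. In particular, it has mass 1. Its sign is uniform and independent of ω. By Lemma 8, its image under (1) is exactly k-wise uniform.

**The no-instance.** With high probability L/2≤|𝓛|≤2L, and then φ₁ has mass in [3/4,3/2]. Let V_ω be the unit tensor ⊗_j(v^j_{z,i_j}/√s). At any image of (ω′,σ′) under (1), ψ_ω equals σ′⟨V_ω,V_{ω′}⟩. So the parts of φ₁ with uniform sign contribute nothing to the integral of f, and that integral is

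$$\frac\alpha L\Big|\sum_{(\omega,\sigma)\in\mathcal L}\sigma V_\omega\Big|^2 .$$

The diagonal terms of the squared norm sum to |𝓛|. Given |𝓛|≤2L, the off-diagonal sum is centered and has variance O(L²/s^k), by (G1). Thus the integral is at least α/4 with high probability.

Since E_U f=0, we may apply Lemma 10 and Lemma 5(b) with p=f+C₀. With high probability, the image of the normalized φ₁ has

$$\mathrm{dist}_k\ \ge\ \alpha/(12C_0).\tag{5}$$

### 4.4 Indistinguishability

**Lemma 11.** The Poisson samples with random intensities mφ₀ and mφ₁ have laws at total variation distance o(1). (They may be defined arbitrarily when ℋ is not regular.)

*Proof.* Put θ=mw≤1. Each heavy atom ω produces a *record* (ω,N₊,N₋). The counts are independent Poisson variables of mean θ/2, giving its numbers of samples of each sign.

Each light atom produces a Poisson number of samples with mean a, all of one sign. Give it a record of the same form if this number is at least two.

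The light atoms sampled exactly once form an independent Poisson process of intensity Lae^{−a}ū=mαe^{−a}ū. This exactly restores the uniform term subtracted in φ₁. So, in both experiments, the samples not listed in records form a *background* process that is conditionally Poisson with intensity

$$m\Big(1-w\sum_{\omega\in\mathcal H}K_\omega\Big)\bar u .$$

Reveal the background and the multiset Ξ of all records, without saying which records are heavy. This determines the sample, so it suffices to compare the laws of this information.

*Step 1: the records.* They form a Poisson process with some intensity ν₀ in the first experiment, and ν₀+ν₁ in the second. Here ν₁ is supported on counts (t,0) and (0,t) with t≥2. Direct calculation gives

$$\Delta:=\sum\frac{\nu_1^2}{\nu_0}=\frac{L^2}{2r}\,e^{\theta-2a}\sum_{t\ge2}\frac{(2a^2/\theta)^t}{t!}.$$

By (4), a²/θ=8κs^{−ε}√r/L=o(1). Hence Δ=O(s^{−2ε}). The χ²-divergence between the two laws of Ξ is e^Δ−1=o(1).

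*Step 2: the background given the records.* In the second experiment, conditionally on Ξ, each record e is light independently with probability π_e=ν₁(e)/(ν₀(e)+ν₁(e)). Let π=(π_e)_{e∈Ξ}. Then E|π|²≤Δ. The locations of the records have intensity at most (r+La²)u≤2ru. So with high probability Ξ is regular and |π|²≤√Δ. Fix such a Ξ, and write K_e for the kernel at the location of e.

In the first experiment, the background intensity has density

$$\Gamma=m\Big(1-w\sum_{e\in\Xi}K_e\Big)\ge m/2$$

with respect to ū. In the second, it has density Γ+mw∑_{e∈J}K_e, where J is the random set of light records. Let J′ be an independent copy of J. The formula for Poisson likelihood ratios gives

$$1+\chi^2=\mathbb E\exp\Big(\sum_{e\in J,\,e'\in J'}m^2w^2\,\mathbb E_u\frac{K_eK_{e'}}{\Gamma}\Big)\le\mathbb E\exp(\mathbf 1_J^{\mathsf T}Q\mathbf 1_{J'}),$$

where Q_{ee′}=2mw²E_u|K_eK_{e′}|.

The matrix Q is symmetric with nonnegative entries. By regularity and (2), its row sums are at most κmw≤1. Average first over J′ and then over J, using e^t−1≤2t and e^{2t}−1≤7t on [0,1]. We obtain

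$$1+\chi^2\le\mathbb E\exp(2\,\mathbf 1_J^{\mathsf T}Q\pi)\le\exp(7\pi^{\mathsf T}Q\pi)\le\exp(7|\pi|^2)=1+o(1).$$

Together with Step 1, this proves the lemma. ∎

**Proof of Theorem 2(a,b).** Take α=13C₀δ, which is at most 1/4 for δ≤δ₀. Suppose first that α≥1/L.

Both Poisson samples contain at least m/2 points with high probability. Given the instance and the sample size, the points in random order are independent draws from the normalized measure. Apply (1) to each. By (5), a tester using at most m/2 samples would distinguish the experiments with advantage 1/3−o(1). This contradicts Lemma 11, so S_k(n,δ)>m/2.

For k≥10, (4) and the bound on D give

$$m\ge c\,s^{-3\varepsilon}\min\{s^{5k/8-1}\delta^{-2},\ s^{2(k-1)/3}\delta^{-4/3}\}.$$

For k=3, the second term defining r is the larger, and m≥c·s^{4/3−2ε}δ^{−4/3}. Rescaling ε gives the stated bounds.

If α<1/L, then L^{2/3}α^{−4/3}≤α^{−2}, and the bounds follow from part (c), proved next. ∎

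## 5. Proof of Theorem 2(c)

Let F have characteristic 2 and size in (n/4,n/2]. Restrict the vectors y_z, for z∈F^h, to F∖{0}. For uniform z, the vector y_z is 2h-wise uniform by the BCH bound. So if z, z′ and a sign b are independent and uniform, then x=(by_z,by_{z′}) is k-wise uniform. This is the yes-instance.

Let d=Θ(n^h) be the number of h-subsets of F∖{0}. For g∈ℝ^d, put q_g(y)=d^{−1/2}∑_{|S|=h}g_Sy^S. Then

$$\mathbb E_z\,q_g(y_z)=0,\qquad \mathbb E_z\,q_g(y_z)q_{\tilde g}(y_z)=\langle g,\tilde g\rangle/d .$$

Let 𝒦={g : |q_g(y_z)|≤A for all z}. It is an intersection of O(d) symmetric slabs. By Šidák's inequality [S], its standard Gaussian measure γ(𝒦) is at least the product of the measures of the slabs. This exceeds e^{−d/32} for a large constant A.

Let g be a standard Gaussian conditioned on 𝒦. It has three properties.

- Always |g|²≤A²d.
- With high probability |g|²≥d/2, since the unconditioned failure probability is at most e^{−d/16}.
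- For every v, E e^{⟨v,g⟩}=e^{|v|²/2}γ(𝒦−v)/γ(𝒦)≤e^{|v|²/2}. This uses Anderson's inequality [A]: translating a symmetric convex set cannot increase its Gaussian measure.

For the no-instance, draw independent g,g′ from this law. Give (z,z′) the density 1+ηq_g(y_z)q_{g′}(y_{z′}), where η≤A⁻².

The nonnegative polynomial p=(q_g(x¹)+q_{g′}(x²))² has degree at most k and is at most 4A² on the support. With high probability,

$$\mathbb E_\varphi p-\mathbb E_Up=2\eta|g|^2|g'|^2/d^2\ge\eta/2 .$$

By Lemma 5(b), dist_k(φ)≥η/(8A²).

Let Y,Y′ be independent copies of ⟨g,g̃⟩/d, where g̃ is an independent copy of g. They satisfy E e^{tY}≤e^{t²A²/(2d)}. For m samples with mη²A²<d, the χ²-divergence of the mixture of no-instances from the yes-instance obeys

$$1+\chi^2=\mathbb E(1+\eta^2YY')^m\le\mathbb E\,e^{m\eta^2YY'}\le\big(1-m^2\eta^4A^4/d^2\big)^{-1/2}.$$

So Ω(d/η²) samples are needed. Take η=9A²δ. ∎

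## 6. Sharper testers for k=2 and k=3

We prove Theorem 3. Let k≤3, and let f=f₁+f₂+f₃≥−1 be a multilinear polynomial with homogeneous parts f_j. Averaging f(x) and f(−x) gives f₂≥−1.

Charikar and Wirth [CW] show that every symmetric matrix Q with zero diagonal satisfies

$$\max\{\langle Q,Y\rangle:Y\succeq0,\ Y_{ii}=1\}\le C\log n\cdot\max_{x\in\{\pm1\}^n}x^{\mathsf T}Qx .$$

Apply this to the matrix of −f₂. By semidefinite duality, we can add a diagonal matrix to the matrix of f₂ to obtain A⪰0 with tr A=O(log n). The added diagonal is nonnegative, so

$$f_2(x)\le|x|_A^2:=x^{\mathsf T}Ax\qquad(x\in\mathbb R^n).$$

### 6.1 The spectral test

Let x̃=(1,x), M=E_φ x̃x̃ᵀ−I, and 0<η≤1. By matrix Bernstein, O(n log n/η²) samples estimate M to within (η/4)√(1+‖M‖). This distinguishes M=0 from ‖M‖>η.

If ‖M‖≤η, then any f as in Lemma 5(a) satisfies

$$\mathbb E_\varphi(f_1+f_2)\le e^k\eta+\langle A,\mathbb E_\varphi xx^{\mathsf T}-I\rangle=O(\eta\log n).\tag{6}$$

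For k=2, taking η=cδ/log n proves S₂(n,δ)=O(n log³n/δ²).

### 6.2 Cubics bounded below

Let T be the symmetric tensor with T(x,x,x)=f₃(x) on ℝ^n. A *slice* of a 3-tensor is a matrix obtained by fixing the index in one of its three modes.

**Lemma 12.** If every slice of ν has Frobenius norm at most 1, then |⟨T,ν⟩|≤Λ, where Λ=C log³n.

*Proof.* By multilinearity, f≥−1 on [−1,1]^n. So on this cube, f_odd=f₁+f₃ satisfies |f_odd|≤1+f₂≤1+|x|²_A. Also

$$f_3(x)=\tfrac43\big(f_{\rm odd}(x)-2f_{\rm odd}(x/2)\big).$$

Polarizing and rescaling gives, for any H≥max(|x|_∞,|y|_∞,|z|_∞),

$$|T(x,y,z)|\le C\big(H^3+H(|x|_A^2+|y|_A^2+|z|_A^2)\big).\tag{7}$$

Let G_a be the Gram matrix of the slices of ν in mode a. Its diagonal entries are at most 1, so its norm is at most n. Let P_{a,0} be its spectral projection for [0,2), and P_{a,t} its spectral projection for [2^t,2^{t+1}) when t≥1.

Expand ν using these projections in all three modes. Group the terms by their smallest index t and the first mode attaining it. For each t≤log₂n this gives three pieces. Up to permuting modes, each has the form

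$$\nu'=(P_{1,t}\otimes\Pi_2\otimes\Pi_3)\nu,$$

where Π_a is the sum of P_{a,t′} over t′≥t or over t′>t. The matrix 2^tΠ_a has diagonal entries at most 1. This is clear for t=0, and follows from 2^tΠ_a⪯G_a otherwise.

For independent standard Gaussian vectors g,g′, put

$$x=\nu'(\cdot,g,g'),\qquad y=2^{t/2}\Pi_2g,\qquad z=2^{t/2}\Pi_3g' .$$

Then E[x⊗y⊗z]=2^tν′. The covariance of x is at most P_{1,t}G₁P_{1,t}, which is at most both G₁ and 2^{t+1}I. So all three vectors have coordinate variances at most 1 and covariance at most 2^{t+1}I.

Let H be their largest coordinate in absolute value. Hypercontractivity gives ‖H‖₃=O(log n). It also shows that |x|²_A, |y|²_A and |z|²_A have L² norm O(2^t tr A). Taking expectations in (7) yields

$$|\langle T,\nu'\rangle|\le C(2^{-t}\log^3n+\log^2n).$$

Sum over the pieces. ∎

**Corollary 13.** There is a partition of [n] into O(log n) sets I₀,I₁,… with |I_t|≤2^{t+1} such that, for a≤b,c, the restriction of T to I_a×I_b×I_c has Frobenius norm at most 6Λ·2^{−a/2}.

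*Proof.* By Lemma 12 and norm duality, T=T¹+T²+T³ with ∑_{l,i}‖T^l_i‖_F≤Λ, where T^l_i is the i-th slice of T^l in mode l. Put

$$d_i=\frac1n+\frac1\Lambda\sum_l\|T^l_i\|_F,\qquad I_t=\{i:2^{-t}<d_i\le2^{1-t}\}.$$

Since ∑d_i≤2, we have |I_t|≤2^{t+1} and ∑_{i∈I_t}d_i²≤2^{2−t}. So each T^l has Frobenius norm at most 2Λ·2^{−a/2} on the box. ∎

### 6.3 The tester for k=3

Put η=cδ/log⁶n, and first run the spectral test. In the rest of the analysis we may assume ‖M‖≤η, so that E_φxxᵀ⪯2I.

Apply Lemma 6 with X=x⊗x, N=n² and λ=n^{2/3}. Write X_j=x_j⊗x_j for its samples. By matrix Bernstein, avg_j x_jx_jᵀ⪯3I with probability at least 0.99.

Regard the third moment μ=E_φ xXᵀ as an n×n² matrix. It is zero when φ is 3-wise uniform. With g_j=μBX_j∈ℝ^n, we have

$$\mu=\operatorname{avg}_j\,g_j\otimes x_j\otimes x_j+\lambda\mu B.\tag{8}$$

Consider three conditions:

1. |g_j|_∞≤η for all j.
2. Every row of λμB has norm at most η.
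3. ‖μBΣ̂^{1/2}‖≤η, or equivalently avg_j g_jg_jᵀ⪯η²I.

With Õ(n^{4/3}/η²) samples, we can distinguish μ=0 from the failure of any of them. For conditions 1 and 2, apply Lemma 6(i) and (ii) to X′=x_iX for every coordinate i. Each such X′ has second moment Σ. Repeat the test in (ii) O(log n) times to allow a union bound, and use the same samples for all i.

For condition 3, apply matrix Bernstein to Z=xvᵀ, where v=Σ̂^{1/2}BX. We have |v|²≤N/λ=n^{4/3} and Evvᵀ⪯2I. Therefore

$$\|Z\|\le n^{7/6},\qquad\|\mathbb EZZ^{\mathsf T}\|\le2n^{4/3},\qquad\|\mathbb EZ^{\mathsf T}Z\|\le2n .$$

The tester rejects if any test reports a failure. It remains to show that conditions 1–3 imply dist₃(φ)≤δ.

Suppose not. Take f from Lemma 5(a), and split E_φf₃=⟨T,μ⟩ over the O(log³n) boxes of Corollary 13. Both tensors are symmetric, so it suffices to bound a box I_a×I_b×I_c with a≤b,c. Substitute (8).

By condition 2 and Cauchy–Schwarz, the last term of (8) contributes at most

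$$6\Lambda2^{-a/2}\cdot\eta\,2^{(a+1)/2}=O(\Lambda\eta).$$

The first term contributes η times the average of T(g_j/η,x_j,x_j), with the three arguments restricted to I_a, I_b and I_c. By condition 1, (7) applies with H=1. By condition 3 and the bound on avg_j x_jx_jᵀ, each restricted argument has empirical second moment at most 3I. So this contribution is O(η(1+tr A))=O(η log n).

Together with (6), this gives E_φf=O(η log⁶n), which is less than δ for small c. That contradicts Lemma 5(a), and proves Theorem 3. ∎

## 7. Closeness for odd k

We prove Theorem 4.

**The upper bound for k=3.** Let φ be (β,3)-wise uniform, and take f as in Lemma 5(a). Cauchy–Schwarz gives E_φ(f₁+f₂)≤e³nβ. The tensor T vanishes on repeated indices. The third-moment tensor with those entries set to zero has slices of norm at most nβ. So Lemma 12 gives E_φf₃≤Λnβ, and hence dist₃(φ)=O(βn log³n).

**The lower bound.** Let k=2h+1. Use k blocks x⁰,…,x^{2h} of size s, where s is a power of two with n/(2k)<s≤n/k. Let H be an s×s Hadamard matrix with entries ±1. Put

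$$\ell=s^{-1/2}\sum_ix^0_i,\qquad q=s^{-h/2}\sum_{i_1,\dots,i_h}x^1_{i_1}H_{i_1i_2}x^2_{i_2}\cdots H_{i_{h-1}i_h}x^h_{i_h}.$$

The form q is the classical example of Bohnenblust and Hille [BH]. Let q′ be the same form on the last h blocks.

All coefficients of q are ±s^{−h/2}, so E_Uq²=1. Since ‖H‖=√s, we have |q|≤√s everywhere, and likewise for q′. The weighted AM–GM inequality gives

$$s^{-1/(2h)}|\ell qq'|\le|\ell|\,|qq'|^{1-1/(2h)}\le\ell^{2h}+q^2+q'^2 .$$

Therefore the degree-k polynomial

$$p=\ell^{2h}+q^2+q'^2+s^{-1/(2h)}\ell qq'$$

is nonnegative on the cube.

Next, every subset E of a cube with measure greater than 1−e^{−2k}/4 supports a k-wise uniform distribution. Otherwise, the separating hyperplane theorem gives a mean-zero polynomial of degree at most k that is negative on E. This contradicts the anticoncentration bound in Section 2.

Take A=3e^k. By Chebyshev's inequality, each of the sets {|ℓ|≤A}, {|q|≤A} and {|q′|≤A} supports a k-wise uniform distribution on its own variables. By averaging, make these distributions invariant under negating any block. Let ν be their product, and define

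$$\varphi=(1+\eta\,\ell qq')\,\nu,\qquad\eta=\beta s^{k/2}\le A^{-3}.$$

The last inequality holds when β≤c·n^{−k/2}, and it makes φ a probability distribution.

For 1≤|S|≤k, we have E_φx^S=ηE_ν[ℓqq′x^S]. By the sign symmetry, this vanishes unless S has exactly one element in each block. In that case the expectation factors into three moments of degree at most 2h, which agree with their values under U. So E_φx^S is η times the coefficient of x^S in ℓqq′, namely ±β. Thus φ is (β,k)-wise uniform.

Only the last term of p contains monomials meeting every block. Hence E_φp−E_Up=s^{−1/(2h)}η. Finally, p=O(1) on the support of φ, so Lemma 5(b) gives

$$\mathrm{dist}_k(\varphi)\ge c\,s^{-1/(2h)}\eta=\Omega\big(n^{k/2-1/(k-1)}\beta\big).$$

For k≥5, the exponent exceeds the conjectured (k−1)/2 by at least 1/4. ∎
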